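\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dg}{\operatorname{dg}}
\newcommand{\db}{\operatorname{db}}
\newcommand{\hd}{\operatorname{dh}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\title[Homological dimensions of $C(K)$]{On Helemskii's problem on the homological dimensions of $C(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{global dimension; bidimension; Hochschild cohomology; commutative C$^*$-algebra; uniform algebra}

\subjclass[2020]{46M18, 46H25, 46J10, 46L05}

\begin{abstract} We prove that the global dimension and the bidimension of $C[0,1]$ are infinite. The same holds for every $C(K)$ such that no derived set of $K$ of finite order is empty, for the disc algebra, and for $H^\infty$. This determines both dimensions for all separable uniform algebras. We also show that, in each degree $n\geq 3$, the algebra $C[0,1]$ has non-zero cohomology with coefficients in some symmetric Banach bimodule, although its cohomology with coefficients in itself vanishes.
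\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex Banach algebra and let $Y$ be a left Banach $A$-module. In the terminology of \cite{He89}, the \emph{homological dimension} $\hd_A Y$ is the least $n$ such that $\Ext_A^{n+1}(Y,Z)=0$ for every left Banach $A$-module $Z$, and it is $\infty$ if there is no such $n$. Here $\Ext$ is computed from projective resolutions which split as complexes of Banach spaces. The \emph{global dimension} $\dg A$ is the supremum of the numbers $\hd_A Y$. The \emph{bidimension} $\db A$ is the least $n$ such that the continuous Hochschild cohomology group $\mathcal{H}^{n+1}(A,X)$ vanishes for every Banach $A$-bimodule $X$. One always has $\dg A\leq \db A$. A bimodule $X$ is \emph{symmetric} if $ax=xa$ for all $a\in A$ and $x\in X$.\smallskip

The cohomology of $C(K)$, for a compact Hausdorff space $K$, was studied by H. Kamowitz in 1962. Ten years later B.E. Johnson proved that $C(K)$ is amenable, so that its cohomology with dual coefficients vanishes in all positive degrees. For coefficients which need not be dual, their work gives the following.

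\begin{theorem}\label{t KJ}{\rm\cite{Ka,Jo}} For every symmetric Banach $C(K)$-bimodule $X$ we have $\mathcal{H}^1(C(K),X)=\mathcal{H}^2(C(K),X)=0$. $\hfill\Box$
\end{theorem}

The basic results on the dimensions are due to A.Ya. Helemskii.

\begin{theorem}\label{t He}{\rm\cite{He89}} A commutative Banach algebra with infinite spectrum has global dimension at least $2$. A closed ideal of $C(K)$ is a projective module if and only if its spectrum is paracompact. $\hfill\Box$
\end{theorem}

Let us say that a topological space has \emph{finite height} if its derived set of some finite order is empty, and \emph{infinite height} otherwise. For infinite metrizable $K$ of finite height, both dimensions of $C(K)$ are known to be $2$, and S.B. Tabaldyev \cite{Ta} proved additivity formulas for this class of algebras. In the opposite direction, W. Moran \cite{Mo} obtained non-metrizable spaces $K$ with $\dg C(K)=\infty$. Neither result applies to the unit interval. The next question goes back to Helemskii (see \cite{He89,He94} for this circle of problems).

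\begin{problem}\label{problem 1} What are $\dg C[0,1]$ and $\db C[0,1]$? Are they finite?
\end{problem}

Theorem \ref{t KJ} leaves a companion question.

\begin{problem}\label{problem 2} Let $n\geq 3$. Does $\mathcal{H}^n(C[0,1],X)$ vanish for every symmetric Banach bimodule $X$? Does it vanish for $X=C[0,1]$?
\end{problem}

We know of no earlier solution to either problem, and we solve both. Theorem \ref{t main} shows that $\dg A=\db A=\infty$ for every uniform algebra $A$ whose Choquet boundary has infinite height. This covers $C[0,1]$, $\ell^\infty$, the disc algebra and $H^\infty$, and it yields the dimensions of every separable uniform algebra (Corollary \ref{c separable}). The first question in Problem \ref{problem 2} has a negative answer for every $n\geq3$ (Theorem \ref{t symmetric}), and the second has a positive answer (Proposition \ref{p self}). We do not determine the dimensions for non-metrizable $K$ of finite height.\smallskip

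The plan of the proof resembles that in the work of J.C. Cabello and A.M. Peralta on weak-2-local derivations on $B(H)$ \cite[\S 2]{CP}. They compress a map to finite dimensional corners and control all the compressions at once, by testing the map on a single sum of mutually orthogonal pieces. They then take a limit of the compressions and identify it by an identity principle. We take similar steps with a hypothetical splitting of the bar resolution. Three classical ideas are used: Whitley's proof that $c_0$ is not complemented in $\ell^\infty$ \cite{Wh} (a fact which also underlies the first part of Theorem \ref{t He}), the spreading models of Brunel and Sucheston \cite{BS}, and the unboundedness of triangular truncation \cite{KP}.\smallskip

Section 2 contains the boundedness principle (Theorem \ref{t bounded}) and the identity principle (Theorem \ref{t identity}). The latter says that a suitable limit of the compressions is given by one algebraic formula, the same on all finite sets. In Section 3 we show that no such formula exists, and deduce the main results.

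\section{Boundedness of splittings on finite dimensional corners}

Throughout this section $A$ is a uniform algebra on a compact Hausdorff space $K$, and $\Gamma\subseteq K$ is its Choquet boundary. Recall that $p\in\Gamma$ if and only if, for every open $V\ni p$ and every $\varepsilon>0$, there is $b\in A$ with $\|b\|=b(p)=1$ and $|b|\leq\varepsilon$ off $V$ (see \cite[Chapter 2]{Br}). For $A=C(K)$ we have $\Gamma=K$.\smallskip

For $E\subseteq\Gamma$ we put $E^{(0)}=E$, and we let $E^{(k+1)}$ be the set of accumulation points of $E^{(k)}$ \emph{in $\Gamma$}. For $E,F\subseteq\Gamma$ and open $U\subseteq K$, induction gives
\begin{equation}\label{eq derived} (E\cup F)^{(k)}=E^{(k)}\cup F^{(k)},\qquad U\cap E^{(k)}\subseteq (U\cap E)^{(k)}.
\end{equation}

The following estimate is well known (compare \cite{AG}).

\begin{lemma}\label{l diagonal} Let $\Lambda$ be a bounded $r$-linear form on a seminormed space, $r\geq1$. Suppose that $\|\sum_{l=1}^L\lambda_l w_i^l\|\leq 2$ for $1\leq i\leq r$ and all unimodular scalars $\lambda_l$. Then $\sum_{l=1}^L|\Lambda(w_1^l,\ldots,w_r^l)|\leq 2^r\|\Lambda\|$.
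\end{lemma}

\begin{proof} After multiplying each $w_1^l$ by a unimodular scalar, we may assume that the numbers $\Lambda(w_1^l,\ldots,w_r^l)$ are non-negative. Their sum is the expectation of $\Lambda(\sum_l\zeta_lw_1^l,\ldots,\sum_l\zeta_lw_r^l)$, where the $\zeta_l$ are independent and uniformly distributed on the $r$-th roots of unity.
\end{proof}

Let $S$ be a set and let $x,t\in S$. We write $P_k(S)$ for the vector space with basis $[s_1,\ldots,s_k]$ ($s_i\in S$), so that $P_0(S)$ is spanned by the empty tuple $[\,]$. Define $d=d_{x,t}:P_k(S)\to P_{k+1}(S)$ by
\begin{align*} d[s_1,\ldots,s_k]={}&[x,s_1,\ldots,s_k]+\sum_{i=1}^k(-1)^i[s_1,\ldots,s_i,s_i,\ldots,s_k]\\ &+(-1)^{k+1}[s_1,\ldots,s_k,t].
\end{align*}
For a tuple $a=(a_1,\ldots,a_k)$ of functions on $S$ we set $\langle a,[s_1,\ldots,s_k]\rangle=\prod_i a_i(s_i)$. When $S$ is finite, this identifies $P_k(S)$ with the $k$-linear forms on $\mathbb{C}^S$, and $d_{x,t}$ with the Hochschild coboundary
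\begin{align*} (\delta_{x,t}\phi)(a_1,\ldots,a_{k+1})={}&a_1(x)\phi(a_2,\ldots,a_{k+1})+\sum_{i=1}^k(-1)^i\phi(\ldots,a_ia_{i+1},\ldots)\\ &+(-1)^{k+1}\phi(a_1,\ldots,a_k)a_{k+1}(t).
\end{align*}
In particular $d^2=0$. Functions of $(s_1,\ldots,s_k)$ will be extended linearly to $P_k(S)$.\smallskip

Let $n\geq 1$. A \emph{kernel of order $n$} is a function $\Theta:A^n\times\Gamma^{n+2}\to\mathbb{C}$ such that $\Theta(a;\bx)$ is $n$-linear in $a=(a_1,\ldots,a_n)$. We call $\Theta$ \emph{regular} if it has the following two properties.
\begin{enumerate}[(R1)]
\item There is $C>0$ such that, for every $a$ and every finite $F\subseteq\Gamma$, the restriction of $\Theta(a;\cdot)$ to $F^{n+2}$ has norm at most $C\prod_i\|a_i\|$ in the projective tensor product $\ell^\infty(F)^{\pt(n+2)}$.
\item For every $a$ and $\varepsilon>0$ there is a finite partition of $\Gamma$ such that $\Theta(a;\cdot)$ has oscillation at most $\varepsilon$ on each product of $n+2$ cells.
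\end{enumerate}
Note that (R1) implies $|\Theta(a;\bx)|\leq C\prod_i\|a_i\|$. We say that $\Theta$ \emph{splits} if, for all $x,t\in\Gamma$,
\begin{align}
\delta_{x,t}\,\Theta(\,\cdot\,;x,\xi,t)&=0 &&(\xi\in P_n(\Gamma)),\label{eq S1}\\
\Theta(a;x,d_{x,t}\xi,t)&=\langle a,d_{x,t}\xi\rangle &&(a\in A^n,\ \xi\in P_{n-1}(\Gamma)).\label{eq S2}
\end{align}
If these identities hold whenever $x=t$, we say that $\Theta$ \emph{splits on the diagonal}.\smallskip

Fix a set $J$ of cardinality $(2^\lambda)^+$, where $\lambda=|A|+|K|$. Put $\Omega=\Gamma\times J$ and
$$Y=\ell^\infty(\Omega),\qquad (ay)(t,j)=a(t)\,y(t,j).$$
The minimal projection of $Y$ at $\omega\in\Omega$ is denoted by $e_\omega$. Our boundedness principle concerns compressions to these projections.

\begin{theorem}\label{t bounded} If $\hd_AY\leq n$, where $n\geq1$, then there is a regular kernel of order $n$ which splits.
\end{theorem}

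\begin{proof} The bar resolution of $Y$ consists of the modules $B_k=A^{\pt(k+1)}\pt Y$ and the maps
$$\partial(a_0\otimes\cdots\otimes a_{k+1})=\sum_{i=0}^k(-1)^i a_0\otimes\cdots\otimes a_ia_{i+1}\otimes\cdots\otimes a_{k+1}\qquad(a_{k+1}\in Y).$$
Each $u\in B_k$ defines a function on $K^{k+1}\times\Omega$, and for $\omega=(t,j)$ we have
\begin{equation}\label{eq adjoint} (\partial u)(x,\xi,\omega)=u(x,d_{x,t}\xi,\omega)\qquad(\xi\in P_{k-1}(K)).
\end{equation}
Since $u$ is a limit of finite sums of elementary tensors,
\begin{equation}\label{eq tb} \{u(\cdot,\omega):\omega\in\Omega\}\ \hbox{ is totally bounded in } C(K^{k+1}).
\end{equation}

Let $Z$ be the kernel of $\partial:B_n\to B_{n-1}$. As $\Ext^{n+1}_A(Y,Z)=0$, the cocycle $\partial:B_{n+1}\to Z$ equals $r\partial$ for a bounded module map $r:B_n\to Z$. The module map $\theta=\mathrm{id}-r:B_n\to B_n$ satisfies
\begin{equation}\label{eq theta} \theta\partial=0,\qquad \partial\theta=\partial.
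\end{equation}
Write $\theta(a,y)=\theta(1\otimes a_1\otimes\cdots\otimes a_n\otimes y)$, and define the compressions
$$\Theta_j(a;z,t)=\theta(a,e_{(t,j)})\big(z,(t,j)\big)\qquad(j\in J,\ z\in K^{n+1},\ t\in\Gamma).$$

Apply the first identity in \eqref{eq theta} to $1\otimes a_1\otimes\cdots\otimes a_{n+1}\otimes e_{(t,j)}$. Since $a_{n+1}e_{(t,j)}=a_{n+1}(t)e_{(t,j)}$, we get \eqref{eq S1} for $\Theta_j$. The second identity and \eqref{eq adjoint} give \eqref{eq S2}. If $F\subseteq\Gamma$ is finite and $(\epsilon_s)_{s\in F}$ are independent random signs, then
$$\Theta_j(a;z,t)=\mathbb{E}\Big[\epsilon_t\,\theta\Big(a,\sum_{s\in F}\epsilon_se_{(s,j)}\Big)\big(z,(t,j)\big)\Big]\qquad(t\in F).$$
Hence $\Theta_j$ satisfies (R1) with $C=\|\theta\|$. It remains to find a $j$ for which (R2) holds.\smallskip

There are at most $2^\lambda$ functions on $A^n\times K^{n+1}\times\Gamma$. So there is $J_0\subseteq J$ with $|J_0|=|J|$ such that $\Theta_j$ is one and the same function $\Theta$ for all $j\in J_0$. For $j\in J_0$, let $\Phi(j)$ be the set of those $j'\in J_0\setminus\{j\}$ for which $\theta(a,e_{(t',j')})(z,(t,j))\neq0$ for some $a,z,t,t'$. A bounded functional on $Y$ is non-zero on only countably many $e_\omega$, and thus $|\Phi(j)|<\lambda^+<|J_0|$. Hajnal's free set theorem \cite{Ha} states that, under such a bound, there is a subset of $J_0$ of full cardinality in which $j'\notin\Phi(j)$ for any two members $j,j'$. Choosing distinct $j_1,j_2,\ldots$ in this subset, we have
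\begin{equation}\label{eq free} \theta(a,e_{(t',j_l)})\big(z,(t,j_k)\big)=0\qquad(k\neq l)
\end{equation}
for all $a,z,t,t'$.\smallskip

Fix $a$. We claim that $\{\Theta(a;\cdot,t):t\in\Gamma\}$ is totally bounded in $C(K^{n+1})$. If not, there are $\eta>0$, a sequence $(t_k)$ in $\Gamma$ and a countable set $D\subseteq K^{n+1}$ such that
$$\sup_{z\in D}|\Theta(a;z,t_k)-\Theta(a;z,t_l)|>\eta\qquad(k\neq l).$$
Put $\omega_k=(t_k,j_k)$. For $M\subseteq\mathbb{N}$, let $y_M\in Y$ be the pointwise sum of the mutually orthogonal projections $e_{\omega_l}$, $l\in M$. For $k\in\mathbb{N}$ and $z\in D$, the formula
$$\mu_{k,z}(M)=\theta(a,y_{M\setminus\{k\}})(z,\omega_k)$$
defines a finitely additive measure of bounded variation on $\mathbb{N}$. By \eqref{eq free} it vanishes on finite sets.

Take an uncountable family of infinite subsets of $\mathbb{N}$ with finite pairwise intersections. Each $\mu_{k,z}$ is non-zero on only countably many members of the family. Hence some member $M$ satisfies $\mu_{k,z}(M)=0$ for all $k$ and all $z\in D$. For this single element $y_M$ we get
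$$\theta(a,y_M)(z,\omega_k)=\Theta(a;z,t_k)\qquad(k\in M,\ z\in D),$$
which contradicts \eqref{eq tb}. This proves the claim.\smallskip

By the claim and the Stone--Weierstrass theorem, $\Theta(a;\cdot)$ is a uniform limit of finite sums of products $g_0(x_0)\cdots g_{n+1}(x_{n+1})$ of bounded functions on $\Gamma$. This gives (R2).
\end{proof}

\begin{remark}\label{r metrizable}{\rm If $K$ is metrizable, the theorem also holds with $J$ a singleton, that is, with $Y=\ell^\infty(\Gamma)$. Only the claim needs a new proof. Suppose it fails. Since $C(K^{n+1})$ is separable, there are distinct $t_k\in\Gamma$ and a weak$^*$-null sequence $(\varphi_k)$ in $C(K^{n+1})^*$ with $\inf_k|\varphi_k(\Theta(a;\cdot,t_k))|>0$. By \eqref{eq tb}, the functionals $\nu_k(y)=\varphi_k(\theta(a,y)(\cdot,t_k))$ form a weak$^*$-null sequence in $\ell^\infty(\Gamma)^*$. Phillips' lemma gives $\sum_l|\nu_k(e_{t_l})|\to0$, a contradiction.}
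\end{remark}

For symmetric coefficients no compression is needed.

\begin{proposition}\label{p sym kernel} Let $n\geq1$, and suppose that $\mathcal{H}^{n+1}(A,X)=0$ for every symmetric Banach $A$-bimodule $X$. Then there is a regular kernel of order $n$ which splits on the diagonal.
\end{proposition}

\begin{proof} Let $A$ act on the first factor of $C_k=A^{\pt(k+1)}$. The Hochschild boundary
\begin{align*}\partial(a_0\otimes\cdots\otimes a_k)={}&\sum_{i=0}^{k-1}(-1)^ia_0\otimes\cdots\otimes a_ia_{i+1}\otimes\cdots\otimes a_k\\ &+(-1)^ka_ka_0\otimes a_1\otimes\cdots\otimes a_{k-1}
\end{align*}
is a module map, and $(\partial u)(x,\xi)=u(x,d_{x,x}\xi)$. Let $X$ be the kernel of $\partial$ in $C_n$, regarded as a symmetric bimodule. The bounded $k$-cochains with values in $X$ correspond to the bounded module maps $C_k\to X$. As before, the hypothesis gives a module map $\theta:C_n\to C_n$ satisfying \eqref{eq theta}. Put
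$$\Theta(a;x_0,\ldots,x_{n+1})=\theta(1\otimes a_1\otimes\cdots\otimes a_n)(x_0,\ldots,x_n).$$
Then \eqref{eq S1} and \eqref{eq S2} hold for $x=t$. Conditions (R1) and (R2) hold because $\theta$ is a bounded map into $A^{\pt(n+1)}$.
\end{proof}

\subsection{An identity principle for regular kernels}

In this subsection $\Gamma$ has infinite height, and $\Theta$ is a regular kernel of order $n$ with constant $C$. We first select the corners along which the limit will be taken.

\begin{lemma}\label{l chain} For every $N\in\mathbb{N}$ there are open sets $V_1\supseteq U_1\supseteq\cdots\supseteq V_N\supseteq U_N$ in $K$, points $p_j\in\Gamma\cap U_j$ and norm-one functions $b_j\in A$ with the following properties for $1\leq j\leq N$. Here $W_j=\{b_i,b_i^2:i\leq j\}$.
\begin{enumerate}[$(a)$]
\item $|b_j|\leq 1/N$ off $V_j$, $|b_j-1|\leq 1/N$ on $U_j$, and $p_1,\ldots,p_{j-1}\notin V_j$;
\item If $a\in W_j^n$, then $\Theta(a;\bx)$ changes by at most $1/N$ when coordinates of $\bx$ lying in $\{p_j,\ldots,p_N\}$ are replaced by other points of that set;
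\item If $a\in W_j^n$ has $b_j$ or $b_j^2$ as an entry and $\bx\in\{p_1,\ldots,p_{j-1}\}^{n+2}$, then $|\Theta(a;\bx)|\leq 1/N$.
\end{enumerate}
\end{lemma}

\begin{proof} We also construct decreasing sets $E_j\subseteq\Gamma\cap U_j$ with $U_j\cap E_j^{(N-j)}\neq\emptyset$, starting from $U_0=K$ and $E_0=\Gamma$.

Suppose step $j-1$ is complete. Then $U_{j-1}\cap E_{j-1}^{(N-j)}$ is infinite. Given $L\geq N$, choose in this set points $q_1,\ldots,q_L$ with disjoint open neighbourhoods $O_l\subseteq U_{j-1}\setminus\{p_1,\ldots,p_{j-1}\}$. Choose $g_l\in A$ with $\|g_l\|=g_l(q_l)=1$ and $|g_l|\leq1/L$ off $O_l$. Then $\sum_l|g_l^2|\leq\sum_l|g_l|\leq2$.

Condition $(c)$ involves finitely many expressions $|\Theta(a;\bx)|$, and their number does not depend on $L$. If we substitute $g_l$ for $b_j$ in one of them and sum over $l$, the result is at most $2^nC$ by Lemma \ref{l diagonal}. So, for $L$ large, some $b_j=g_l$ satisfies $(c)$. The sets $V_j=O_l$ and $U_j=\{z\in V_j:|b_j(z)-1|<1/N\}$ then satisfy $(a)$.

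Take a finite partition as in (R2) which works for $\varepsilon=1/N$ and all $a\in W_j^n$. By \eqref{eq derived} it has a cell $Q$ such that $E_j=E_{j-1}\cap U_j\cap Q$ satisfies $q_l\in E_j^{(N-j)}$. In particular $E_j\neq\emptyset$, and we choose $p_j\in E_j$. All the points $p_j,\ldots,p_N$ will lie in $Q$, which gives $(b)$.
\end{proof}

A \emph{universal map} $P_k\to P_l$ is a family of linear maps $P_k(S)\to P_l(S)$, one for each finite set $S$ and each $x,t\in S$, given by a fixed formula
$$[s_1,\ldots,s_k]\mapsto\sum_\alpha c_\alpha[s_{\alpha(1)},\ldots,s_{\alpha(l)}],\qquad s_0=x,\quad s_{k+1}=t.$$
Here $\alpha$ runs over the maps $\{1,\ldots,l\}\to\{0,\ldots,k+1\}$, and the $c_\alpha$ are constants. For example, $d$ is universal. Linear combinations and compositions of universal maps are universal.

\begin{theorem}\label{t identity} Suppose that $\Gamma$ has infinite height and that $\Theta$ is a regular kernel of order $n$. If $\Theta$ splits, then there is a universal map $T:P_n\to P_n$ with
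\begin{equation}\label{eq T} dT=0\ \hbox{ on } P_n,\qquad Td=d\ \hbox{ on } P_{n-1}.
\end{equation}
If $\Theta$ splits on the diagonal, then there is a universal map satisfying \eqref{eq T} whenever $x=t$.
\end{theorem}

\begin{proof} \emph{Step 1: the limit.} Fix the objects of Lemma \ref{l chain} for every $N$, and fix a free ultrafilter $\mathcal{U}$ on $\mathbb{N}$. Let $\mathcal{W}$ be the vector space whose basis consists of the symbols $\beta_s^e$, with \emph{index} $s\in\mathbb{R}\setminus\mathbb{Z}$ and exponent $e\in\{1,2\}$. Integers will stand for points.

Consider an expression involving finitely many indices and integers, and list all of them as $r_1<\cdots<r_q$. Given $j_1<\cdots<j_q\leq N$, replace each symbol $\beta_{r_i}^e$ by $b_{j_i}^e$ and each integer $r_i$ by $p_{j_i}$. Then take the iterated limit
$$\lim_{j_1\to\mathcal{U}}\cdots\lim_{j_q\to\mathcal{U}}\ \lim_{N\to\mathcal{U}}.$$
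Adding unused numbers to the list does not change the result, so finite linear identities and inequalities pass to the limit. Applied to the norm of $A$, to evaluation at a point, and to $\Theta$, this procedure gives a seminorm $\|w\|$ on $\mathcal{W}$, values $w(k)$ for $k\in\mathbb{Z}$, and $n$-linear forms $\vartheta(\,\cdot\,;\bx)$ on $\mathcal{W}$ of norm at most $C$, for $\bx\in\mathbb{Z}^{n+2}$. On basis symbols, $\vartheta$ depends only on the exponents and on the relative order of the indices and the coordinates of $\bx$.

By Lemma \ref{l chain}$(a)$, $\beta_s^e(k)$ is $1$ if $s<k$ and $0$ if $s>k$. Also, for $i\leq j$, the function $b_i^e-b_j^{e'}$ has modulus at most $2$ everywhere and at most $4/N$ off $V_i\setminus U_j$. The sets $V_i\setminus U_j$ belonging to disjoint intervals $[i,j]$ are disjoint. Therefore
\begin{equation}\label{eq humps} \Big\|\sum_{l=1}^L\lambda_l\big(\beta_{s_l}^{e_l}-\beta_{s'_l}^{e'_l}\big)\Big\|\leq2\max_l|\lambda_l|\qquad(s_1\leq s'_1<s_2\leq s_2'<\cdots).
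\end{equation}

\emph{Step 2: $\vartheta(w_1,\ldots,w_n;\bx)=0$ if some $w_i$ vanishes at all coordinates of $\bx$.} Let $I$ be an open interval containing no coordinate of $\bx$. Call $\beta_s^e-\beta_{s'}^{e'}$ a \emph{hump in $I$} if $s,s'\in I$. We show that $\vartheta(w;\bx)=0$ when one entry of $w$ is a hump in $I$ and the others are basis symbols. We use induction, for all $I$ at once, on the number $r$ of those other entries whose index lies in $I$.

Choose an index $s_0\in I$ smaller than all the indices in $I$ which occur in $w$. Subtract $\beta_{s_0}^1$ from each of the $r$ entries just mentioned, and let $\gamma$ be the resulting value of $\vartheta$. Now $r+1$ entries are humps in $I$, and the remaining entries have indices outside $I$. Move the indices lying in $I$, preserving their order, into each of $L$ disjoint subintervals of $I$. All $L$ copies give the same value $\gamma$. By \eqref{eq humps} and Lemma \ref{l diagonal}, $L|\gamma|\leq2^nC$ for every $L$, so $\gamma=0$.

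If $r=0$ this is the assertion. If $r>0$, expand the $r$ new differences. Then $\gamma$ is $\vartheta(w;\bx)$ plus a signed sum of terms in which at least one of the $r$ entries has become $\beta^1_{s_0}$. These terms vanish by the induction hypothesis for $I\cap(s_0,\infty)$. This completes the induction.

Next, if all entries are basis symbols and some index exceeds every coordinate of $\bx$, then $\vartheta(w;\bx)=0$. This follows from Lemma \ref{l chain}$(c)$, applied to the largest index. Finally, an element of $\mathcal{W}$ which vanishes at the coordinates of $\bx$ is a linear combination of symbols with such large indices and of humps in intervals free of coordinates. Step 2 follows.\smallskip

A function $f$ on a finite set $S\subset\mathbb{Z}$ is represented by the element $\sum_{k\in S}f(k)(\beta^1_{k-1/3}-\beta^1_{k+1/3})$, whose seminorm is at most $2\|f\|_\infty$ by \eqref{eq humps}. By Step 2, $\vartheta(f;\bx)$ is thus well defined for $f=(f_1,\ldots,f_n)\in(\mathbb{C}^S)^n$ and $\bx\in S^{n+2}$, and it depends only on the values of the $f_i$ at the coordinates of $\bx$. It is invariant under order isomorphisms, so it makes sense on every finite linearly ordered set $S$. By (R1),
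\begin{equation}\label{eq V} \|\vartheta(f;\cdot)\|_{\ell^\infty(S)^{\pt(n+2)}}\leq 2^nC\prod_i\|f_i\|_\infty .
\end{equation}

\emph{Step 3: $\vartheta(f;\bx)$ does not depend on the order of $S$.} It suffices to interchange two adjacent elements $u<v$. Let $\gamma$ and $\gamma'$ be the values before and after the interchange. We may assume that $\|f_i\|_\infty\leq1$ for all $i$.

Enlarge $S$ by replacing $u<v$ with $u_1<v_1<\cdots<u_L<v_L$. Let $\widetilde f$ take the value $f(u)$ at every $u_i$, the value $f(v)$ at every $v_j$, and agree with $f$ elsewhere. Let $\bx^{ij}$ be obtained from $\bx$ by writing $u_i$ for $u$ and $v_j$ for $v$. Then
$$G_{ij}:=\vartheta(\widetilde f;\bx^{ij})=\begin{cases}\gamma,& i\leq j,\\ \gamma',& i>j.\end{cases}$$
The value at $\bx^{ij}$ of an elementary tensor of norm one has the form $\xi_i\eta_j$ with $|\xi_i|,|\eta_j|\leq1$. Hilbert's inequality states that $|\sum_{i\neq j}\xi_i\eta_j/(i-j)|\leq\pi\|\xi\|_2\|\eta\|_2$. Together with \eqref{eq V}, it gives
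$$|\gamma-\gamma'|\sum_{k=1}^{L-1}\frac{L-k}{k}=\Big|\sum_{i\neq j}\frac{G_{ij}}{i-j}\Big|\leq 2^nC\pi L.$$
The sum on the left is at least $L(\log L-1)$. Letting $L\to\infty$, we get $\gamma=\gamma'$.\smallskip

\emph{Step 4: for every map $\sigma:S\to S'$ between finite sets,}
\begin{equation}\label{eq natural} \vartheta(f\circ\sigma;\bx)=\vartheta(f;\sigma(\bx))\qquad\big(f\in(\mathbb{C}^{S'})^n,\ \bx\in S^{n+2}\big).
\end{equation}
For injective $\sigma$ this follows from Steps 2 and 3. Suppose that $S'=S\setminus\{v\}$, and that $\sigma$ fixes $S'$ and sends $v$ to $u$. By Step 3 we may place $S$ in $\mathbb{Z}$ so that $u<v$ are its two largest elements. Each $f_i\circ\sigma$ is then represented by a combination of symbols $\beta_s^1$ with $s<u$. Lemma \ref{l chain}$(b)$ gives $\vartheta(f\circ\sigma;\bx)=\vartheta(f\circ\sigma;\sigma(\bx))$, and the last number is $\vartheta(f;\sigma(\bx))$ by Step 2. Every map is a composition of maps of these two kinds, which proves \eqref{eq natural}.\smallskip

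Regard $\bx\in S^{n+2}$ as a map from $\{0,\ldots,n+1\}$ to $S$. By \eqref{eq natural},
$$\vartheta(f;\bx)=\vartheta\big(f\circ\bx;(0,\ldots,n+1)\big)=\sum_\alpha c_\alpha f_1(x_{\alpha(1)})\cdots f_n(x_{\alpha(n)})$$
for constants $c_\alpha$ which do not depend on $S$, $f$ or $\bx$. Hence $\langle f,T\xi\rangle=\vartheta(f;x,\xi,t)$ defines a universal map $T$.\smallskip

\emph{Step 5: the identities.} Apply \eqref{eq S1} and \eqref{eq S2} to the functions $b_j$ and the points $p_j$, and pass to the limit. In \eqref{eq S1}, a product $b_ib_j$ is $b_j^2$ if $i=j$, and it lies within $2/N$ of $b_{\max(i,j)}$ otherwise. In both cases the corresponding symbol represents the pointwise product of the two limit functions. The functions $\beta_s^1$ span $\mathbb{C}^S$ for every finite $S\subset\mathbb{Z}$. Therefore $\vartheta$ satisfies \eqref{eq S1} and \eqref{eq S2} on every finite set, and these identities are exactly \eqref{eq T}. If $\Theta$ splits on the diagonal, the same argument applies with $x=t$.
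\end{proof}

\section{Homological dimensions of $C(K)$ and of uniform algebras}

The last ingredient is purely algebraic.

\begin{lemma}\label{l no formula} For $n\geq1$, no universal map $T:P_n\to P_n$ satisfies \eqref{eq T}. For $n\geq2$, no universal map satisfies \eqref{eq T} whenever $x=t$.
\end{lemma}

\begin{proof} Put $\kappa[s_1,\ldots,s_k]=[s_2,\ldots,s_k]$ if $s_1=x$, and $\kappa[s_1,\ldots,s_k]=0$ otherwise. A direct computation gives $d\kappa+\kappa d=\mathrm{id}$ on $P_k(S)$ for $k\geq1$. So each complex $P_\bullet(S)$ is exact in positive degrees.\smallskip

Suppose that $T$ satisfies \eqref{eq T}. Consider the generic tuple $g=[1,\ldots,n]$, where $S=\{0,\ldots,n+1\}$, $x=0$ and $t=n+1$. A universal map on $P_n$ is determined by its value at $g$, and this value can be prescribed freely. Since $dTg=0$, exactness gives a universal map $h:P_n\to P_{n-1}$ with $dhg=Tg$. Hence $dh=T$, and
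\begin{equation}\label{eq dhd} dhd=d\quad\hbox{ on }P_{n-1}.
\end{equation}
If $n\geq2$, it follows that the universal map $\mathrm{id}-hd$ on $P_{n-1}$ satisfies \eqref{eq T} with $n-1$ in place of $n$. We may therefore assume that $n=1$. Then $h[s]=c\,[\,]$ for a constant $c$, so $hd[\,]=h([x]-[t])=0$. This contradicts \eqref{eq dhd} when $x\neq t$.\smallskip

For the second statement, argue in the same way with $x=t$ throughout, taking $S=\{0,\ldots,n\}$ and $x=t=0$ for the generic tuple. We arrive at \eqref{eq dhd} with $n=2$. Now $h[s,s']=c_0[x]+c_1[s]+c_2[s']$ and $d[s]=[x,s]-[s,s]+[s,x]$. Thus $hd[s]=(c_0+c_1+c_2)[x]$, and $dhd[s]$ is a multiple of $[x,x]$. This contradicts \eqref{eq dhd} when $s\neq x$.
\end{proof}

We can now answer Problem \ref{problem 1}.

\begin{theorem}\label{t main} Let $A$ be a uniform algebra whose Choquet boundary has infinite height. Then $\dg A=\db A=\infty$. In particular, this holds for $A=C(K)$ whenever $K$ has infinite height, and
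$$\dg C[0,1]=\db C[0,1]=\infty.$$
\end{theorem}

\begin{proof} If $\hd_AY\leq n$ for some $n\geq1$, then Theorems \ref{t bounded} and \ref{t identity} produce a universal map satisfying \eqref{eq T}. Lemma \ref{l no formula} excludes this. Hence $\db A\geq\dg A\geq\hd_AY=\infty$.
\end{proof}

By Remark \ref{r metrizable}, the bounded functions on $[0,1]$ already form a $C[0,1]$-module of infinite homological dimension. The next two results answer Problem \ref{problem 2}.

\begin{theorem}\label{t symmetric} Let $A$ be as in Theorem \ref{t main}. For every $n\geq3$ there is a symmetric Banach $A$-bimodule $X$ with $\mathcal{H}^n(A,X)\neq0$.
\end{theorem}

\begin{proof} Otherwise Proposition \ref{p sym kernel} gives a regular kernel of order $n-1\geq2$ which splits on the diagonal. Theorem \ref{t identity} then contradicts the second part of Lemma \ref{l no formula}.
\end{proof}

The proof of the following proposition is Helemskii's construction for projective ideals \cite{He89}, carried out continuously in the base point. Compare also \cite{Ku}, which treats the theory built on the injective tensor product.

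\begin{proposition}\label{p self} If $K$ is a compact metric space, then $\mathcal{H}^n(C(K),C(K))=0$ for every $n\geq1$.
\end{proposition}

\begin{proof} By Theorem \ref{t KJ} we may take $n\geq2$. We may also assume that $K$ has diameter at most $1$. Choose continuous functions $\chi_j\geq0$ on $[0,1]$, for $j\geq0$, which vanish off $(2^{-j-1},2^{-j+1})$ and satisfy $\sum_j\chi_j^2=1$ on $(0,1]$. Put $g_j^t=\chi_j(\operatorname{dist}(t,\cdot))$. At most two of the $g^t_j$ are non-zero at any point. Averaging over signs, we obtain
$$\Big\|\sum_{j=k}^l(f-f(t))g_j^t\otimes g_j^t\Big\|\leq2\sup\big\{|f(s)-f(t)|:\operatorname{dist}(s,t)\leq2^{1-k}\big\}$$
in $C(K)\pt C(K)$. Hence the series $\rho_t(f)=\sum_j(f-f(t))g_j^t\otimes g_j^t$ converges uniformly in $t$, its sum is norm continuous in $t$, and $\|\rho_t(f)\|\leq4\|f\|$.\smallskip

Let $\phi$ be a bounded $n$-cocycle. After the usual correction by a coboundary, we may assume that $\phi$ is normalized, that is, it vanishes when one of its arguments is $1$. Write $\phi_t=\phi(\cdot)(t)$. The formula
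$$\psi(f_1,\ldots,f_{n-1})(t)=\phi_t\big(f_1\otimes\cdots\otimes f_{n-2}\otimes\rho_t(f_{n-1})\big)$$
defines a bounded normalized cochain with values in $C(K)$. Suppose that $f_1,\ldots,f_n$ vanish at $t$. Evaluate at $t$ the cocycle identity for $(f_1,\ldots,f_{n-1},f_ng_j^t,g_j^t)$ and sum over $j$. Since $\sum_jf_n(g_j^t)^2=f_n$ in norm, the result is
$$(\delta\psi)(f_1,\ldots,f_n)(t)+(-1)^n\phi_t(f_1,\ldots,f_n)=0.$$
Both $\delta\psi$ and $\phi$ are normalized, so this holds for arbitrary $f_1,\ldots,f_n$. Thus $\phi=(-1)^{n+1}\delta\psi$.
\end{proof}

For completeness we include the known upper bound in finite height (compare \cite{Ta}).

\begin{proposition}\label{p finite height} If $K$ is compact, metrizable and of finite height, then $\db C(K)\leq2$.
\end{proposition}

\begin{proof} Let $I_j$ be the ideal of functions vanishing on $K^{(j)}$, so that $0=I_0\subseteq\cdots\subseteq I_m=C(K)$ for some $m$. These ideals are projective by Theorem \ref{t He}, and they are complemented subspaces by Borsuk's linear extension theorem. The quotient $Q_j=I_{j+1}/I_j=c_0(K^{(j)}\setminus K^{(j+1)})$ therefore has a projective resolution of length $1$, both as a left and as a right module. The tensor product of these resolutions is a projective bimodule resolution of $Q_j\pt Q_j$ of length $2$.

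By averaging over signs, the map $e_s\mapsto e_s\otimes e_s$ on the unit vectors extends to a contractive bimodule map $Q_j\to Q_j\pt Q_j$. It is a right inverse of multiplication. So each $Q_j$ has dimension at most $2$ as a bimodule. The long exact sequences of $\Ext$ now give the same bound for $I_1,\ldots,I_m$ in turn.
\end{proof}

Two corollaries conclude the paper.

\begin{corollary}\label{c separable} Let $A$ be a uniform algebra on a compact metrizable space $K$. Then
$$\dg A=\db A=\begin{cases}0,&\hbox{if $K$ is finite},\\ 2,&\hbox{if $A=C(K)$ and $K$ is infinite and of finite height},\\ \infty,&\hbox{in all other cases}.\end{cases}$$
In particular, the disc algebra has infinite global dimension.
\end{corollary}

\begin{proof} In the first case $A=\mathbb{C}^K$. The second case follows from Theorem \ref{t He} and Proposition \ref{p finite height}. By Theorem \ref{t main}, it remains to show that $K=\Gamma$ and $A=C(K)$ whenever $\Gamma$ has finite height.

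In that case $\Gamma$ is a finite union of discrete subspaces of $K$, so it is countable. As $K$ is metrizable, the points of $\Gamma$ are peak points, and every $z\in K$ has a representing probability measure $\mu$ carried by $\Gamma$ \cite[Chapter 2]{Br}. Let $p\in\Gamma$ be an atom of $\mu$, and let $b\in A$ peak at $p$. Then $b(z)^k=\int b^k\,d\mu\to\mu(\{p\})>0$, which forces $z=p$. Hence $K=\Gamma$ is countable. Powers of peak functions also show that a measure annihilating $A$ has no atoms, and is therefore zero. Thus $A=C(K)$.
\end{proof}

\begin{corollary}\label{c examples} The algebras $\ell^\infty$, $L^\infty(\mathbb{T})$ and $H^\infty$ have infinite global dimension and infinite bidimension.
\end{corollary}

\begin{proof} Neither $\beta\mathbb{N}\setminus\mathbb{N}$ nor the spectrum of $L^\infty(\mathbb{T})$ has isolated points. The algebra $H^\infty$ is logmodular on the latter space, which is therefore its Choquet boundary. Theorem \ref{t main} applies in all three cases.
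\end{proof}

\end{document}
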